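\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem}{Theorem}
\def\bbC{\mathbb C}
\def\bbR{\mathbb R}
\def\rmi{\mathrm i}
\def\rme{\mathrm e}
\def\rmd{\mathrm d}
\def\calE{\mathcal E}
\def\calI{\mathcal I}
\def\calN{\mathcal N}
\def\calW{\mathcal W}
\def\wt{\widetilde}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}

\title{\bf Soliton resolution for non-abelian loop Toda equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the positive-energy non-abelian loop Toda equations associated with unitary groups, in any rank and for every solution of finite energy. At large times the field splits into solitons obtained by dressing the vacuum and a remainder that tends uniformly to the set of vacua. The velocities and multiplicities of the solitons are computed from the initial data.
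\end{abstract}

\section{Introduction}

Toda equations associated with loop groups \cite{LezSav,Mik} are relativistic field equations with soliton solutions. In the non-abelian case the solitons are regarded as particles carrying internal degrees of freedom. Behind this picture is a claim about dynamics: any solution of finite energy should eventually break up into such particles and radiation of vanishing amplitude. This is the soliton resolution conjecture for these equations.

The solitons themselves can be produced by rational dressing \cite{ZakSha,Mik,TerUhl}, which Nirov and Razumov \cite{NirRaz,NirRaz2} adapted to the non-abelian systems associated with general linear groups. Such a construction does not tell whether all solitons have been found, or whether they emerge from general initial data. These questions are naturally posed for the real forms of positive energy, the homogeneous and symmetric space sine-Gordon theories of \cite{FGHM}. There the number of solitons need not be conserved, since those attached to non-simple roots are unstable \cite{MirFer}.

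The standard approach to large times is the nonlinear steepest descent method \cite{DeiZho}. The results closest to ours are soliton resolution for the abelian sine-Gordon equation \cite{CheLiuLu} and for the three-wave equation \cite{YanFan}, both for generic data in weighted Sobolev spaces. By another method, the Benjamin--Ono equation was recently treated for regular decaying data \cite{GGM}. We know of no such result for non-abelian Toda equations. Finite energy alone allows infinitely many eigenvalues of any multiplicity. It also does not exclude singular inner factors in the spectral data, of the kind that underlies the rogue waves of infinite order \cite{BLM}.

In this paper we prove the conjecture for the equations with values in $\mathrm U(n)$, for any $n$, any block structure and any admissible mass parameters. We assume only that the energy is finite. Along every sequence of times tending to infinity, a subsequence of the field splits into mutually receding solitons given by the dressing formula, and a remainder uniformly close to the vacua. Every eigenvalue of the linear problem is carried away by the solitons with its full multiplicity. An explicit rule, independent of the sequence, distributes this multiplicity among the velocities, and it accounts for the decay and fusion of solitons. The precise statement is the Theorem of section \ref{s:6}.

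Note that the proof uses no Riemann--Hilbert problem. As in Remling's work on Jacobi matrices \cite{Rem}, we show that limits of translates are reflectionless. The main difficulty is a point mass of a singular inner factor at a stationary point of the phase. We exclude its contribution by a Wronskian argument, adapting the device introduced by Steinmetz \cite{Ste}, see also \cite{RuSto}, for the second main theorem with moving targets. The Jost solutions are built from exterior powers as in \cite{BeaCoi,BDT}.

\section{Formulation of unitary loop Toda equations}

Split the coordinates of $\bbC^n$ into $s\ge2$ consecutive blocks of sizes $n_1,\dots,n_s$. Let $E_\alpha$ be the projection onto the $\alpha$th block, and put
\[
A=\sum_\alpha a_\alpha E_\alpha,\quad B=\sum_\alpha b_\alpha E_\alpha,\qquad a_1>\dots>a_s,\quad b_1>\dots>b_s .
\]
The group $H=\mathrm U(n_1)\times\dots\times\mathrm U(n_s)$ is the set of vacua. We write $X_\rmd=\sum E_\alpha XE_\alpha$ for the block-diagonal part of a matrix. For a point $z=(t,x)$ put $z^\pm=(t\pm x)/2$, so that $\partial_\pm=\partial_t\pm\partial_x$. The Toda equation for a mapping $\gamma\colon\bbR^2\to\mathrm U(n)$ is
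\begin{equation}
\partial_+(\gamma^{-1}\partial_-\gamma)=[c_-,\gamma^{-1}c_+\gamma],\qquad c_+=\rmi A,\quad c_-=\rmi B. \label{e:toda}
\end{equation}

When all $n_\alpha=1$ this is the homogeneous sine-Gordon equation of $\mathrm{SU}(n)$. Through a faithful unitary representation, the case $A=B$ contains all homogeneous and symmetric space sine-Gordon equations with $c_+=c_-$. In particular it contains the system solved in \cite[section 5]{NirRaz} for $p=2$ and unitary $\Gamma_1,\Gamma_2$, after the change $z^-\to-z^-$.

In terms of $q_-=\gamma^{-1}\partial_-\gamma$ and $q_+=\partial_+\gamma\,\gamma^{-1}$ we have
\begin{equation}
\partial_+q_-=-[B,\gamma^{-1}A\gamma],\qquad \partial_-q_+=[A,\gamma B\gamma^{-1}]. \label{e:q}
\end{equation}
We allow any continuous $\gamma$ with first derivatives in $L^\infty_{\rm loc}(\bbR_t,L^2_{\rm loc}(\bbR_x))$ that satisfies \eqref{e:toda} in the sense of distributions. By \eqref{e:q}, $q_\pm$ is then the sum of a locally square integrable function of $z^\pm$ and a continuous function with continuous $\partial_\mp$ derivative. This justifies the differentiations below.

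By \eqref{e:q}, $(q_\pm)_\rmd$ depends only on $z^\pm$. The equation has the symmetry $\gamma\to\eta_+^{-1}\gamma\eta_-$, where $\eta_\pm$ are $H$-valued functions of $z^\pm$. Solving two ordinary differential equations for $\eta_\pm$, we can therefore arrange that
\begin{equation}
(q_-)_\rmd=(q_+)_\rmd=0, \label{e:gauge}
\end{equation}
and we always do so.

Let $V=\tr AB-\tr\gamma^{-1}A\gamma B$ and $\varrho=\dist(\gamma,H)$, with the Hilbert--Schmidt norm. With $F_\alpha=E_1+\dots+E_\alpha$ we have
\[
V=\sum_{\alpha,\beta<s}(a_\alpha-a_{\alpha+1})(b_\beta-b_{\beta+1})\tr(F_\alpha F_\beta-\gamma^{-1}F_\alpha\gamma F_\beta).
\]
All the traces are nonnegative, and those with $\alpha=\beta$ equal $|[\gamma,F_\alpha]|^2/2$. Hence $V\ge c\varrho^2$. The equations \eqref{e:q} give $\partial_\pm|q_\mp|^2/2+\partial_\mp V=0$. Thus the density of the energy
\[
\calE(\gamma)=\int_\bbR\Big(\tfrac12|q_-|^2+\tfrac12|q_+|^2+2V\Big)\rmd x
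\]
satisfies a conservation law whose flux is at most the density in absolute value. By a \emph{finite-energy solution} we mean a solution of \eqref{e:toda}, \eqref{e:gauge} with $\calE(\gamma)<\infty$.

For such a solution $\calE$ is conserved and $\sup\varrho^2\le C\calE$. Likewise, $\varrho^2$ in the region $|x|>|t|+R$ is bounded by a constant times the initial energy in $|x|>R$. By \eqref{e:gauge}, $(\partial_-\gamma)_\rmd=((\gamma-\gamma_\rmd)q_-)_\rmd$, and similarly for $\partial_+$. So the first derivatives of $\gamma_\rmd$ are bounded by a multiple of the energy density. It follows that $\gamma(t,x)\to h_\pm\in H$ as $x\to\pm\infty$, locally uniformly in $t$, with $h_\pm$ independent of $t$.

The equation \eqref{e:toda} is the compatibility condition of the system
\begin{equation}
\partial_-T=-(q_-+\rmi\lambda^{-1}B)T,\qquad \partial_+T=-\rmi\lambda\gamma^{-1}A\gamma\,T. \label{e:lax}
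\end{equation}
Let $T(z,w)=T(z,w;\lambda)$ be the solution equal to $I_n$ at $z=w$. It is holomorphic in $\lambda\ne0$, unitary for real $\lambda$, and
\begin{equation}
\|T(z,w)^{\pm1}\|\le\exp\big(C|z-w|\,|\im\lambda|\,(1+|\lambda|^{-2})\big). \label{e:Tbound}
\end{equation}
For a constant $\gamma\in H$ we have $T(z,w)=\rme^{-\rmi\Theta(z-w)}$, where
\[
\Theta(z)=\lambda z^+A+\lambda^{-1}z^-B=\sum_\alpha\theta_\alpha(z)E_\alpha .
\]
The first equation in \eqref{e:lax} can be written as $\partial_-(\gamma T)=-\rmi\lambda^{-1}\gamma BT$. Hence $T$ depends continuously on $\gamma$ in the topology of locally uniform convergence.

A finite-energy solution is uniformly H\"older continuous. Therefore any sequence of translates $\gamma(z_k+\cdot)$ has a subsequence converging locally uniformly, with weak convergence of the derivatives. The limit $\wt\gamma$ is again a finite-energy solution, and the matrices $T$ converge to those of $\wt\gamma$.

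\section{Jost solutions}

\subsection{The linear problem in exterior powers}

Let $\lambda$ lie in the upper half-plane $\bbC_+$, and put $d_\alpha=n_1+\dots+n_\alpha$. For $1\le m\le n$, let $\theta_{[m]}$ be the sum of the first $m$ diagonal entries of $\Theta$. Let $W_m\subset\Lambda^m\bbC^n$ be the span of the $H$-orbit of $e_{[m]}=e_1\wedge\dots\wedge e_m$. It is the top eigenspace of both $A$ and $B$ acting as derivations. For $m=d_\alpha$ it is a line, which we identify with $\bbC$.

With the factor $\rme^{-\rmi\theta_{[m]}}$ removed, the $x$-part of \eqref{e:lax} in $\Lambda^m\bbC^n$ is
\begin{equation}
\partial_xJ=\calN J,\qquad \calN=\calN_0+R, \label{e:J}
\end{equation}
where
\[
\calN_0=\rmi\partial_x\theta_{[m]}-\rmi\partial_x\Theta,\qquad R=\tfrac12q_--\tfrac{\rmi\lambda}2(\gamma^{-1}A\gamma-A),
\]
and matrices act as derivations. The operator $\calN_0$ is diagonal and vanishes on $W_m$. On $W_m^\perp$ its real part is at most $-\varkappa$, where $\varkappa=c\im\lambda\,(1+|\lambda|^{-2})$. We use the subscripts $0$ and $1$ for components in $W_m$ and $W_m^\perp$. We have $R\in L^2(\bbR_x)$. The component $R_{00}$ involves only the block-diagonal part of $R$, so by \eqref{e:gauge} it is $O(|\lambda|\varrho^2)$ and integrable. Finally, $\calN+\calN^*\le0$, because $\gamma^{-1}A\gamma$ has the same eigenvalues as $A$. So the norm of a solution does not increase with $x$.

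Consider the equations
\[
J_0(x)=I+\int_{-\infty}^x(RJ)_0\,\rmd y,\qquad J_1(x)=\int_{-\infty}^x\rme^{\calN_0(x-y)}(RJ)_1\,\rmd y
\]
for $J\colon W_m\to\Lambda^m\bbC^n$, on a left half-line where $\epsilon=\|R_{00}\|_1+\varkappa^{-1}\|R\|_2^2$ is small. In the norm $\|J\|_\infty+\varkappa^{1/2}\|J_1\|_2$ the integral operator is $O(\epsilon^{1/2})$. So there is a solution, and it satisfies $J_0=I+O(\epsilon)$, $J_1=O(\epsilon^{1/2})$. Continuing it to all $x$, we obtain a solution $J^-_m(z,\lambda)$ of \eqref{e:J}. It is holomorphic in $\lambda$, tends to the inclusion of $W_m$ as $x\to-\infty$, and is injective with norm at most $1$.

Any solution bounded at $-\infty$ satisfies the second integral equation, and hence has a limit in $W_m$. By monotonicity of the norm it equals $J^-_m$ applied to this limit. Since $T((t,x),(t',x))$ tends to its vacuum value as $x\to-\infty$, this uniqueness gives
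\begin{equation}
\Lambda^mT(z,w)\,J^-_m(w)=\rme^{-\rmi\theta_{[m]}(z-w)}J^-_m(z). \label{e:cov}
\end{equation}

In the same way the equation $\partial_xJ^+=-J^+\calN$ has a solution $J^+_m\colon\Lambda^m\bbC^n\to W_m$ of norm at most $1$, tending to the orthogonal projection as $x\to+\infty$. It has the dual properties. The functions
\[
\Delta_\alpha=J^+_{d_\alpha}J^-_{d_\alpha}\quad(1\le\alpha<s),\qquad \Delta=\Delta_1\cdots\Delta_{s-1}
\]
are independent of $z$, holomorphic in $\bbC_+$ and bounded by $1$. We call the zeros of $\Delta$ the \emph{eigenvalues} of $\gamma$.

For $\lambda=\rmi\eta$ with $\eta\to0$ we have $\epsilon=O(\eta)$ on the whole line. For $\eta\to\infty$ we use $\Lambda^m\gamma\,J$. It satisfies \eqref{e:J} with $R$ replaced by $q_+/2+\rmi(\gamma B\gamma^{-1}-B)/(2\lambda)$, and then $\epsilon=O(\eta^{-1})$. Thus $J^\pm_m$ tend to the inclusion and the projection as $\eta\to0$. As $\eta\to\infty$ they tend to the corresponding restrictions of $\Lambda^m(\gamma^{-1}h_-)$ and $\Lambda^m(h_+^{-1}\gamma)$. Moreover, $-\log|\Delta(\rmi\eta)|=O(\eta^{\pm1})$ at the two ends.

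Each zero $\mu$ contributes $\frac12\log(1+4\eta\im\mu/|\rmi\eta-\mu|^2)$ to $-\log|\Delta(\rmi\eta)|$. By Fatou's lemma $\sum\im\mu\,(1+|\mu|^{-2})<\infty$. Hence, counting multiplicities,
\begin{equation}
\sum_\mu\frac{\im\mu}{|\mu|}<\infty. \label{e:sum}
\end{equation}

\subsection{The fundamental matrix}

Define a matrix $M(z,\lambda)$, meromorphic in $\bbC_+$, as follows. For $\xi$ in the $\alpha$th block and $d=d_{\alpha-1}$, put
\begin{equation}
M\xi=\Delta_{\alpha-1}^{-1}\;J^+_d\mathbin{\lrcorner}J^-_{d+1}(e_{[d]}\wedge\xi). \label{e:M}
\end{equation}
Here $\lrcorner$ is the contraction of a $d$-covector with a $(d+1)$-vector, and for $\alpha=1$ we mean $M\xi=J_1^-\xi$. For a set $\calI$ of blocks, denote by $[M]_\calI$ the exterior product of the columns of $M$ belonging to these blocks.

By \eqref{e:cov} and its dual,
\begin{equation}
T(z,w)M(w)=M(z)\,\rme^{-\rmi\Theta(z-w)}. \label{e:Mcov}
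\end{equation}
As $x\to-\infty$ we have $J^+_de_{[d]}\to\Delta_{\alpha-1}$. So $M$ is bounded and asymptotically upper triangular with unit diagonal. The uniqueness of $J^-_m$ now gives the first two of the relations
\begin{equation}
[M]_{\{1,\dots,\alpha\}}=J^-_{d_\alpha},\qquad \det M=1,\qquad |\Delta M|\le C . \label{e:Mprop}
\end{equation}
The third is clear from \eqref{e:M}, and $C$ does not depend on $z$ or $\lambda$. The limits of $J^\pm_m$ found above give
\begin{equation}
\lim_{\eta\to0}M(z,\rmi\eta)=I_n,\qquad \lim_{\eta\to\infty}M(z,\rmi\eta)=\gamma(z)^{-1}h_-. \label{e:Mlim}
\end{equation}
We put $P_\alpha=ME_\alpha M^{-1}$. Then $\Delta^nP_\alpha$ is bounded.

Suppose that $\gamma(z_k+\cdot)\to\wt\gamma$, and mark the objects attached to $\wt\gamma$ by a tilde. By Montel's theorem, $J^\pm_m(z_k+z)$ converge along a subsequence. The limits are bounded solutions of the linear problem for $\wt\gamma$, so
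\begin{equation}
J^-_m(z_k+z)\to\wt J^-_m(z)\delta^-_m,\qquad J^+_m(z_k+z)\to\delta^+_m\wt J^+_m(z), \label{e:delta}
\end{equation}
with bounded holomorphic $\delta^\pm_m(\lambda)\in\mathrm{End}\,W_m$. In particular,
\begin{equation}
\Delta_\alpha=\delta^+_{d_\alpha}\wt\Delta_\alpha\,\delta^-_{d_\alpha}. \label{e:div}
\end{equation}
By \eqref{e:M}, $M(z_k+z)$ tends to $\wt M(z)$ multiplied on the right by a block-diagonal matrix. Hence $P_\alpha(z_k+z)\to\wt P_\alpha(z)$ wherever $\Delta\ne0$.

\subsection{Functions of bounded type}

We recall some classical facts \cite{deB,RosRov}. A nonzero quotient $f$ of bounded holomorphic functions in $\bbC_+$ is said to be of bounded type. It is the product of a quotient of Blaschke products, an outer function and a singular factor
\[
\exp\Big(\rmi\int\frac{1+\xi\lambda}{\xi-\lambda}\,\rmd\sigma(\xi)\Big).
\]
Here $\sigma=\sigma(f)$ is a finite signed singular measure on $\bbR\cup\{\infty\}$. For a vector or a matrix, $\sigma(f)$ denotes the infimum of the measures of its nonzero entries.

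\begin{itemize}
\item[(a)] For scalars, $\sigma(fg)=\sigma(f)+\sigma(g)$ and $\sigma(f+g)\ge\min(\sigma(f),\sigma(g))$.
\item[(b)] If $f$ is bounded near a real interval, then $\sigma(f)\ge0$ on it. For bounded $f$, the mass at $\infty$ is $-\limsup_{\eta\to\infty}\eta^{-1}\log|f(\rmi\eta)|$. The other point masses are obtained from this by M\"obius transformations, up to positive factors.
\item[(c)] If $f$ is holomorphic, $\sigma(f)\ge0$ and $\|f\|\le1$ almost everywhere on $\bbR$, then $\|f\|\le1$ in $\bbC_+$.
\item[(d)] If $f_k\to f$ pointwise, the $f_k$ are uniformly bounded and $\sigma(f_k)\ge\sigma_0$, then $\sigma(f)\ge\sigma_0$.
\end{itemize}

By \eqref{e:Tbound}, $T^{\pm1}$ is of bounded type, with $\sigma\ge0$ on $\bbR\setminus\{0\}$. Since $|\Delta(\rmi\eta)|\to1$ at both ends, $\sigma(\Delta)$ has no mass at $0$ or $\infty$. Thus $\sigma(M^{\pm1})$ and $\sigma(P_\alpha)$ are nonnegative at these two points.

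\section{Rational dressing}

Take a finite or infinite sequence of points $\mu_j\in\bbC_+$ satisfying \eqref{e:sum}, and nonzero vectors $u_j\in\bbC^n$. Starting from $G_0=I_n$, define recursively
\begin{gather*}
T_{j-1}(z)=G_{j-1}(z)\,\rme^{-\rmi\Theta(z)}G_{j-1}(0)^{-1},\\
G_j(z)=\big(I_n+(\chi_{\mu_j}-1)\Pi_j(z)\big)G_{j-1}(z),\qquad \chi_\mu(\lambda)=\frac{1-\lambda/\mu}{1-\lambda/\bar\mu},
\end{gather*}
where $\Pi_j(z)$ is the orthogonal projection onto the vector $T_{j-1}(z;\mu_j)u_j$. This choice cancels the residues, so that $T_j^{\pm1}$ is holomorphic in $\bbC_+$ for every $j$.

The matrix $\psi=G_j^{-1}$ is a rational dressing matrix normalized at $\lambda=0$, and its value at $\infty$ solves \eqref{e:toda} \cite{ZakSha,TerUhl,NirRaz}. We call a mapping
\begin{equation}
\gamma(z)=h\,\Big(I_n+\Big(\frac{\mu_1}{\bar\mu_1}-1\Big)\Pi_1(z)\Big)\Big(I_n+\Big(\frac{\mu_2}{\bar\mu_2}-1\Big)\Pi_2(z)\Big)\cdots,\qquad h\in H, \label{e:sol}
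\end{equation}
a \emph{soliton solution} with poles $\mu_j$. We have
\[
|\chi_\mu(\lambda)-1|\le\frac{2\im\mu}{|\mu|}\,\frac{|\lambda|}{\im\lambda}.
\]
So in the infinite case $G_j$ converges uniformly in $z$, locally uniformly in $\bbC_+$, and uniformly on the ray $\rmi[0,\infty]$. In particular, an infinite product \eqref{e:sol} is a uniform limit of finite ones on the whole plane. The limit of the $G_j$ is a contraction whose determinant is a Blaschke product. Hence it is inner, that is, its boundary values are unitary.

We now give a criterion for a solution to be of this form.

\begin{proposition}\label{p:1}
Let $\gamma$ be a finite-energy solution. Suppose that for all $z$ and $\alpha$ the boundary values of $P_\alpha(z)$ on $\bbR$ are Hermitian and $\sigma(P_\alpha(z))\ge0$. Then $\gamma$ is a soliton solution whose poles are eigenvalues of $\gamma$. The product \eqref{e:sol} is finite if $\gamma$ has finitely many eigenvalues, and $\gamma$ is constant if it has none.
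\end{proposition}

\begin{proof}
Let $\chi$ be the Blaschke factor of $\Delta^n$. By (c), $\chi P_\alpha$ is bounded. In the Hardy space $H^2(\bbC_+,\bbC^n)$, the functions with $P_\alpha f=f$ form a closed subspace, invariant under bounded holomorphic multipliers and containing $\chi P_\alpha H^2$. By the Beurling--Lax theorem \cite{Lax} it equals $G^\alpha H^2(\bbC_+,\bbC^{n_\alpha})$, where $G^\alpha$ is a bounded holomorphic $n\times n_\alpha$ matrix with isometric boundary values.

The matrix $G^\alpha(\mu)$ is injective at each $\mu\in\bbC_+$. Indeed, if $G^\alpha(\mu)\xi=0$, then $G^\alpha\xi/(\lambda-\mu)$ belongs to our subspace, which forces $\xi=0$.

The boundary values of the $P_\alpha$ are mutually orthogonal projections, so $G=(G^1,\dots,G^s)$ is inner. Since $\chi H^2\subset GH^2$, the matrix $\chi G^{-1}$ is bounded. Thus $\det G$ divides $\chi^n$ and $\sigma(G^{\pm1})\ge0$.

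Now factor $G$ following Potapov \cite{Pot}. If $G(\mu)u=0$, divide $G$ on the right by $I_n+(\chi_\mu-1)\Pi$, where $\Pi$ projects onto $u$. The quotient is inner. After all the zeros of $\det G$ have been used, the quotient is a contraction with unimodular determinant, hence a constant unitary matrix. So $G$ has unitary limits at both ends of the imaginary axis. The matrix $\delta=G^{-1}M$ is block-diagonal. By \eqref{e:Mlim} the limit of $G$ at $\lambda=0$ lies in $H$, and we normalize it to $I_n$.

By \eqref{e:Mcov},
\[
F:=G(z)^{-1}T(z,0)G(0)\,\rme^{\rmi\Theta(z)}=\delta(z)\delta(0)^{-1}.
\]
The first expression shows that $F$ is unitary on $\bbR$ and that $\sigma(F^{\pm1})\ge0$ on $\bbR\setminus\{0\}$. The second shows that $\sigma(F^{\pm1})\ge0$ at $0$ and $\infty$, and that $F$ is block-diagonal. Its blocks have no poles, because each $G^\alpha$ is everywhere injective. The same holds for $F^{-1}$. By (c), $F$ is a constant unitary matrix, and letting $\lambda\to0$ we get $F=I_n$. Hence $\delta$ does not depend on $z$, and \eqref{e:Mlim} gives $\gamma(z)=hG(z;\rmi\infty)^{-1}$ with a constant $h\in H$.

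It remains to compare $G$ with the limit $G_\infty$ of the recursion whose data $\mu_j,u_j$ are those of the factorization of $G(0)$. By the maximum principle, $T_j^{\pm1}$ converge to holomorphic matrices $T_\infty^{\pm1}$ in $\bbC_+$. Therefore $G(z)G_\infty(z)^{-1}=T(z,0)T_\infty(z)^{-1}$ is holomorphic and invertible. By (c) it is constant, and so equals $I_n$.
\end{proof}

\section{Limits at infinity}

Here we verify the criterion of Proposition \ref{p:1} for every limit $\wt\gamma$ of translates $\gamma(z_k+\cdot)$ with $\tau_k=|z_k|\to\infty$. Since $z_k$ can be replaced by $z_k+z$, it suffices to consider the point $z=0$. Write
\[
T_k=T(z_k,0),\quad \Theta_k=\Theta(z_k),\quad M_k=M(z_k),\quad M_0=M(0),
\]
so that
\begin{equation}
T_kM_0=M_k\,\rme^{-\rmi\Theta_k}. \label{e:main}
\end{equation}
Passing to a subsequence, we assume that $z_k/\tau_k\to\hat z$ and that $\Delta M_k\to\Delta M_\infty$ locally uniformly. Then $\wt P_\alpha=M_\infty E_\alpha M_\infty^{-1}$.

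A prime denotes the derivative in $\lambda$. The functions
\[
\hat\theta'_\alpha=\hat z^+a_\alpha-\hat z^-b_\alpha/\lambda^2
\]
take pairwise distinct values at all but finitely many points of $\bbR\setminus\{0\}$. We call the exceptional points \emph{stationary}.

We will use the following consequence of Cramer's rule and $\det M_\infty=1$. The entries of $\sum_{\alpha\in\calI}\wt P_\alpha$ are bilinear forms with constant coefficients in $[M_\infty]_\calI$ and $[M_\infty]_{\calI^c}$. Hence
\begin{equation}
\sigma\Big(\sum_{\alpha\in\calI}\wt P_\alpha\Big)\ge\sigma([M_\infty]_\calI)+\sigma([M_\infty]_{\calI^c})\ge\sum_{\alpha=1}^s\sigma([M_\infty]_{\{\alpha\}}). \label{e:cramer}
\end{equation}

\subsection{The boundary values}

\begin{lemma}\label{l:1}
The boundary values of $\wt P_\alpha$ are Hermitian almost everywhere.
\end{lemma}

\begin{proof}
Differentiating \eqref{e:main}, we obtain
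\begin{equation}
M_k'M_k^{-1}-\rmi M_k\Theta_k'M_k^{-1}=T_k'T_k^{-1}+T_kM_0'M_0^{-1}T_k^{-1}. \label{e:diff}
\end{equation}
Let $\omega=\Delta^{n+1}\lambda^2/(\lambda+\rmi)^2$, and let $Q_k$ be the product of $\omega/\tau_k$ and either side of \eqref{e:diff}. By \eqref{e:Mprop} and the Cauchy estimates, $\Delta^{n-1}M_k^{-1}=O(1)$ and $\Delta^2M_k'=O(1/\im\lambda)$.

Fix $0<\varepsilon<1/2$ and put $y_k=\varepsilon/\tau_k$. The left side of \eqref{e:diff} shows that the functions $Q_k(\lambda+\rmi y_k)$ are uniformly bounded in $\bbC_+$. It also shows that they converge pointwise to $-\rmi\omega X$, where $X=\sum\hat\theta_\alpha'\wt P_\alpha$. So their boundary values converge weakly-$*$ in $L^\infty(\bbR)$.

Now use the right side of \eqref{e:diff}, for $\xi$ in a compact interval of $\bbR\setminus\{0\}$. By \eqref{e:Tbound}, $T_k^{\pm1}$ is uniformly bounded within distance $2/\tau_k$ of the interval. A bounded holomorphic function $f$ satisfies $yf'(\xi+\rmi y)\to0$ at each point where it has a nontangential limit. Applying this to $\Delta$ and $\Delta M_0$, we see that the contribution of the last term of \eqref{e:diff} to $Q_k(\xi+\rmi y_k)$ tends to zero boundedly almost everywhere.

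Put $S_k=\tau_k^{-1}T_k'T_k^{-1}$. On the interval it is anti-Hermitian and uniformly bounded. The Cauchy estimates give $|S_k(\xi+\rmi y_k)-S_k(\xi)|\le C\varepsilon$. If $S$ is a weak-$*$ limit point of $S_k$, we conclude that $|\rmi\omega X+\omega S|\le C\varepsilon$ almost everywhere. Since $\varepsilon$ is arbitrary, $X=\rmi S$ is Hermitian. At nonstationary points the $\wt P_\alpha$ are its spectral projections.
\end{proof}

\subsection{The nonstationary points}

\begin{lemma}\label{l:2}
If $\xi_0\in\bbR\setminus\{0\}$ is not stationary, then $\sigma(\wt P_\alpha)\ge0$ near $\xi_0$.
\end{lemma}

\begin{proof}
We have $\im\theta_\alpha=\im\lambda\,(z^+a_\alpha-z^-b_\alpha/|\lambda|^2)$. So in a small upper half-disc centred at $\xi_0$ the numbers $\im\theta_\alpha(z_k)$ keep a fixed strict order for large $k$, with gaps at least $c\tau_k\im\lambda$. Let $\calI$ be a final segment in this order. Put $m=\sum_{\alpha\in\calI}n_\alpha$ and
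\[
Y_k=\exp\Big(\rmi\sum_{\alpha\in\calI}n_\alpha\theta_\alpha(z_k)\Big)\Lambda^mT_k .
\]
Substitute $T_k=M_k\rme^{-\rmi\Theta_k}M_0^{-1}$. We find that $\|Y_k\|\le C|\Delta|^{-n^2}$ in the half-disc. We also find that $Y_k$ converges to a rank one matrix whose entries are, up to signs, those of $[M_\infty]_\calI\otimes[M_0]_{\calI^c}$.

The subharmonic function $\log\|Y_k\|$ is continuous up to the boundary and vanishes on the diameter. On the arc it is bounded by $C-n^2\log|\Delta|$, which is integrable with respect to harmonic measure. Hence the $Y_k$ are uniformly bounded in the half-disc of half the radius. By (a) and (b),
\[
\sigma([M_\infty]_\calI)+\sigma([M_0]_{\calI^c})\ge0\quad\text{near }\xi_0 .
\]

On the other hand, \eqref{e:main} gives $\sigma([M_k]_{\calI^c})\ge\sigma([M_0]_{\calI^c})$ on $\bbR\setminus\{0\}$. By (d), applied after multiplication by $\Delta^n$, this inequality passes to $M_\infty$. Now \eqref{e:cramer} shows that $\sigma(\sum_{\alpha\in\calI}\wt P_\alpha)\ge0$ near $\xi_0$. Each $\wt P_\alpha$ is the difference of two such sums.
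\end{proof}

\subsection{The stationary points}

It remains to exclude negative masses at finitely many points.

\begin{lemma}\label{l:3}
For every $\lambda_0\in\bbR\setminus\{0\}$ we have $\sigma(\wt P_\alpha)(\{\lambda_0\})\ge0$.
\end{lemma}

\begin{proof}
\emph{A valuation.} Put $\zeta=1/(\lambda_0-\lambda)$. The half-planes $\im\zeta>c$, $c>0$, are the discs in $\bbC_+$ tangent to $\bbR$ at $\lambda_0$. Consider the ring of functions that are holomorphic and of polynomial growth in some such half-plane, and put
\[
\val f=-\limsup_{\eta\to\infty}\eta^{-1}\log\big|f|_{\zeta=\rmi\eta}\big| .
\]
The canonical factorization in a half-plane shows that $\val$ is a nonnegative valuation. It also shows that a bound $|f|\le C|\zeta|^K$ in $\im\zeta>c$ improves to
\begin{equation}
|f|\le C|\zeta|^K\rme^{-(\im\zeta-c)\val f}. \label{e:PL}
\end{equation}
Since $f'=\zeta^2\rmd f/\rmd\zeta$, the Cauchy estimates give $\val f'\ge\val f$.

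We extend $\val$ to the field of fractions, where the last inequality still holds. Call an element \emph{integral} if $\val\ge0$. Logarithmic derivatives are integral, as are derivatives of integral elements. A nonzero function meromorphic near $\lambda_0$ has valuation zero. On functions of bounded type, $\val$ is a fixed positive multiple of the mass of $\sigma$ at $\lambda_0$.

Put $N_k=\Delta M_k$ for $k=0,\dots,\infty$, and $\ell=\val\det N_0=n\val\Delta$. The valuation of a vector is the minimum over its entries. By \eqref{e:cramer}, it is enough to prove that
\begin{equation}
\sum_\alpha\val[N_\infty]_{\{\alpha\}}\ge\ell. \label{e:goal}
\end{equation}

Choose a constant $n\times n$ matrix $g$ with the following property. For each $\alpha$, the minor $D_\alpha$ of $gN_\infty$ formed by the first $n_\alpha$ rows and the columns of the $\alpha$th block has $\val D_\alpha=\val[N_\infty]_{\{\alpha\}}$. A generic $g$ will do. Indeed, the covectors that raise the valuation of a given vector form a proper subspace, while decomposable covectors span the whole space.

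\smallskip
\emph{A Wronskian.} Let $\mathcal V_d$ be the complex vector space of functions that are polynomials of degree at most $d$ in the entries of $N_0$. Its dimension grows at most polynomially in $d$. So we can choose $d$ with $r=\dim\mathcal V_d$ and $r_1=\dim\mathcal V_{d+1}$ such that $r_1/r$ is as close to $1$ as we please. Let $f=(f_1,\dots,f_r)$ be a basis of $\mathcal V_d$, and let $w\ne0$ be its Wronskian.

The space $\mathcal V_d$ is annihilated by a monic differential operator of order $r$ with integral coefficients. To construct it, start with $\mathcal D_0=1$ and put
\[
\mathcal D_j=\Big(\frac{\rmd}{\rmd\lambda}-\frac{(\mathcal D_{j-1}f_j)'}{\mathcal D_{j-1}f_j}\Big)\mathcal D_{j-1}.
\]
In the same way $\mathcal V_{d+1}$ is annihilated by such an operator of order $r_1$.

Let $s_p$ be the number of blocks with $n_\alpha\ge p$, so that $\sum_ps_p=n$. Let $y_p$ be the $p$th row of the matrix $gT_kN_0=gN_k\rme^{-\rmi\Theta_k}$. Denote by $\calW_k$ the determinant of order $nr$ whose rows are the derivatives
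\[
(f\otimes y_p)^{(m)},\qquad p\ge1,\quad 0\le m<rs_p .
\]
We estimate it by means of each of the two expressions for $y_p$.

\smallskip
\emph{The first expression.} Let $x_1,\dots,x_n$ be the rows of $N_0$, and put $u_{c,m}=(f\otimes x_c)^{(m)}$. The entries of $T_k$ are holomorphic at $\lambda_0$. So each row of $\calW_k$ is a combination of the $u_{c,m}$ with integral coefficients. The entries of $f\otimes x_c$ lie in $\mathcal V_{d+1}$, so only the orders $m<r_1$ are needed. By the Cauchy--Binet formula, $\val\calW_k$ is at least the least valuation of a maximal minor of the $nr_1\times nr$ matrix with rows $u_{c,m}$, $m<r_1$.

By the Leibniz rule, the minor formed by the rows with $m<r$ equals $\pm w^n(\det N_0)^r$. We claim that every other row is a combination of these rows with coefficients of valuation at least $-\ell$. Each $u_{c,m}$ is an integral combination of the vectors $f^{(j)}\otimes e_b$, and the operator $\mathcal D_r$ reduces them to those with $j<r$. Differentiating the identity
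\[
f\otimes e_b=\sum_c(N_0^{-1})_{bc}\,f\otimes x_c
\]
$j<r$ times proves the claim, because $N_0^{-1}$ and all its derivatives have valuation at least $-\ell$.

A maximal minor contains at most $n(r_1-r)$ of the other rows. Therefore
\begin{equation}
\val\calW_k\ge n\val w+r\ell-n(r_1-r)\ell . \label{e:lower}
\end{equation}

\smallskip
\emph{The second expression.} The function $\rme^{\rmi r\tr\Theta_k}\calW_k$ is a universal polynomial in $f$, $gN_k$, the $\theta'_\alpha(z_k)$ and their derivatives. We claim that its degree in the $\theta_\alpha'$ and their derivatives is at most
\[
K=r^2\sum_p\frac{s_p(s_p-1)}2 ,
\]
and that the part of degree $K$ is
\begin{equation}
C\prod_{\alpha<\beta}(\theta'_\alpha-\theta'_\beta)^{r^2\min(n_\alpha,n_\beta)}\;w^n\prod_\alpha D_{\alpha,k}^{\,r},\qquad C\ne0. \label{e:top}
\end{equation}
Here $D_{\alpha,k}$ is defined as $D_\alpha$, with $N_k$ in place of $N_\infty$.

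Let $y_{p\alpha}\in\bbC^{n_\alpha}$ be the $\alpha$th block of the $p$th row of $gN_k$. In the columns of this block, the row $(p,m)$ equals
\[
\rme^{-\rmi\theta_\alpha}\sum_{j\le m}\binom mj\big((-\rmi\theta_\alpha')^{m-j}+\text{terms of lower degree}\big)(f\otimes y_{p\alpha})^{(j)} .
\]
Apply the Laplace expansion along the blocks. Each term has degree at most $\sum(m-j)$, the sum being over all rows. It contains, for each $\alpha$, the determinant of $rn_\alpha$ vectors of the form $(f\otimes y_{p\alpha})^{(j)}$.

The vectors of order at most $j$ lie in the space $\langle f,\dots,f^{(j)}\rangle\otimes\bbC^{n_\alpha}$, of dimension at most $(j+1)n_\alpha$. So in a nonzero determinant the sum of the orders is at least $n_\alpha r(r-1)/2$. Equality requires each order $j=0,\dots,r-1$ to occur exactly $n_\alpha$ times. The degree is therefore at most
\[
\sum_p\frac{rs_p(rs_p-1)}2-\frac{nr(r-1)}2=K .
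\]

In the case of equality, the determinant for the block $\alpha$ is
\[
\pm w^{n_\alpha}\prod_{j<r}\det(y_{p\alpha})_{p\in S_{\alpha j}},
\]
where each $S_{\alpha j}$ is a set of $n_\alpha$ distinct indices. The index $p$ occurs in these sets $rs_p$ times in total. There are $rs_1$ sets, so each of them contains $1$. After that only $rs_2$ sets have room left, so each of these contains $2$, and so on. Thus $S_{\alpha j}=\{1,\dots,n_\alpha\}$. The part of degree $K$ is therefore $w^n\prod D_{\alpha,k}^{\,r}$ times a universal polynomial in the $\theta'_\alpha$.

To find this polynomial, take linear $\theta_\alpha$ and $f_j=\lambda^{j-1}$. Let $y_{p\alpha}$ be the $p$th unit vector for $p\le n_\alpha$, and zero otherwise. The determinant then splits into a product over $p$ of the Wronskians of the functions $\lambda^{j-1}\rme^{-\rmi\theta_\alpha}$ with $n_\alpha\ge p$. These are confluent Vandermonde determinants, which gives \eqref{e:top}.

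\smallskip
\emph{Passage to the limit.} Put $\Phi_k=\tau_k^{-K}\rme^{\rmi r\tr\Theta_k}\calW_k$. The functions $f$ and $N_k$ are bounded in $\bbC_+$ uniformly in $k$. In the half-plane $\im\zeta>1$ we have $\im\lambda\ge|\zeta|^{-2}$. So the Cauchy estimates give a polynomial bound for $\Phi_k$ there, independent of $k$.

By \eqref{e:top}, $\Phi_k$ converges pointwise to $w^n\prod D_\alpha^r$ times a nonzero rational function. By \eqref{e:PL}, the lower bound \eqref{e:lower}, which holds also for $\Phi_k$, passes to the limit. Hence
\[
\sum_\alpha\val D_\alpha\ge\ell-n\ell\,(r_1/r-1).
\]
Letting $r_1/r\to1$, we obtain \eqref{e:goal}.
\end{proof}

Lemmas \ref{l:1}--\ref{l:3} and Proposition \ref{p:1} give the following result.

\begin{proposition}\label{p:2}
Let $\gamma$ be a finite-energy solution and $|z_k|\to\infty$. Then every limit $\wt\gamma$ of the translates $\gamma(z_k+\cdot)$ is a soliton solution, and all the conclusions of Proposition \ref{p:1} hold for it.
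\end{proposition}

In particular, suppose that a finite-energy solution reproduces itself under a nonzero translation of the plane, up to constant factors from $H$. Then it is given by \eqref{e:sol}. So dressing yields all travelling and all time-periodic solutions of finite energy.

\section{Deriving soliton resolution}\label{s:6}

\subsection{The spectral data and the result}

Fix $\mu\in\bbC_+$. For a set $\calI$ of blocks, let $\kappa_\calI$ be the least order at $\mu$ of the entries of $[M(0)]_\calI$, with $\kappa_\varnothing=0$. These integers depend only on the initial data.

For real $v$, order the blocks by increasing values of
\[
(1+v)|\mu|^2a_\alpha-(1-v)b_\alpha ,
\]
that is, by increasing $\im\theta_\alpha$ at $\lambda=\mu$ and $(t,x)=(1,v)$. This order is strict except at the \emph{critical velocities}
\begin{equation}
v_{\alpha\beta}(\mu)=\frac{(b_\alpha-b_\beta)-|\mu|^2(a_\alpha-a_\beta)}{(b_\alpha-b_\beta)+|\mu|^2(a_\alpha-a_\beta)}\in(-1,1),\qquad\alpha<\beta. \label{e:vel}
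\end{equation}
For noncritical $v$, let $\calI_\beta$ be the set of blocks preceding $\beta$, and put
\[
\nu_\alpha(\mu,v)=\sum_{\beta=1}^\alpha\big(\kappa_{\calI_\beta\cup\{\beta\}}-\kappa_{\calI_\beta}\big).
\]
This is a step function of $v$. Numbers of the type $\kappa_\calI$ are familiar from the polytopes attached to points of the affine Grassmannian \cite{Kam}, but we use nothing from that theory.

\begin{theorem}
Let $\gamma$ be any finite-energy solution of \eqref{e:toda}, and let $t_k\to+\infty$. After passing to a subsequence, there is an empty, finite or countable family of nonconstant finite-energy soliton solutions $\gamma^{(l)}$, together with points $x_k^{(l)}$, having the following properties.
\begin{itemize}
\item[\rm(i)] We have $|x_k^{(l)}-x_k^{(l')}|\to\infty$ for $l\ne l'$, and $x_k^{(l)}/t_k\to v_l\in(-1,1)$. Uniformly on compact sets,
\[
\gamma(t_k+t,x_k^{(l)}+x)\to\gamma^{(l)}(t,x).
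\]
\item[\rm(ii)] Away from the solitons the field tends uniformly to the vacua. That is, the numbers
\[
\varepsilon_L=\lim_{R\to\infty}\limsup_{k\to\infty}\ \sup\big\{\varrho(t_k+t,x):\ |t|\le1,\ |x-x^{(l)}_k|\ge R\text{ for }l\le L\big\}
\]
tend to zero as $L\to\infty$. If the family has $L$ members, then $\varepsilon_L=0$.
\item[\rm(iii)] For all $\mu\in\bbC_+$, $1\le\alpha<s$ and $v\in\bbR$,
\begin{gather}
\sum_l\ord_\mu\Delta_\alpha^{(l)}=\ord_\mu\Delta_\alpha, \label{e:total}\\
\sum_{l:\,v_l=v}\ord_\mu\Delta^{(l)}_\alpha=\nu_\alpha(\mu,v+0)-\nu_\alpha(\mu,v-0). \label{e:rule}
\end{gather}
Every pole $\mu$ of $\gamma^{(l)}$ is an eigenvalue of $\gamma$, and $v_l$ is one of its critical velocities \eqref{e:vel}.
\end{itemize}
If $\gamma$ has finitely many eigenvalues, then the family is finite and each $\gamma^{(l)}$ is obtained by rational dressing. Finally, $\sup_x\varrho(t,x)\to0$ as $t\to+\infty$ if and only if $\gamma$ has no eigenvalues.
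\end{theorem}

We prove the theorem in the next two subsections.

\subsection{Extracting the solitons}

Suppose that $L\ge0$ sequences have been chosen and that $\varepsilon_L>0$. Along a subsequence we can find points $x_k^{(L+1)}$, receding from all the earlier ones, such that $\varrho(t_k+t,x_k^{(L+1)})\ge\varepsilon_L/2$ for some $|t|\le1$. We may assume that the translates converge to a limit $\gamma^{(L+1)}$, and that \eqref{e:delta} holds. The limit is nonconstant, and $\calE(\gamma^{(L+1)})\ge c\varepsilon_L^2$. By Proposition \ref{p:2} it is a soliton solution.

The bound for $\varrho$ outside the light cone gives $|x_k^{(L+1)}|\le t_k+O(1)$. So we may also assume that $x_k^{(L+1)}/t_k\to v_{L+1}\in[-1,1]$.

Weak lower semicontinuity gives $\sum_l\calE(\gamma^{(l)})\le\calE(\gamma)$. Hence either the process stops, or $\varepsilon_L\to0$. A diagonal subsequence satisfies (i) and (ii), except that we have still to show $|v_l|<1$.

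\subsection{Counting the solitons}

We first compute the limit of $M$ along a noncritical ray.

\begin{lemma}\label{l:4}
Let $z_k=(t_k,vt_k)$, where $v$ is not critical for $\mu$. Then any limit $M_\infty$ of $M(z_k)$ satisfies $\ord_\mu[M_\infty]_{\{1,\dots,\alpha\}}=\nu_\alpha(\mu,v)$.
\end{lemma}

\begin{proof}
Consider the germs at $\mu$ of meromorphic vectors $\xi$ such that $M_0\xi$ is holomorphic. They form a free module over the ring of holomorphic germs. The vectors supported in a given set $\calI$ of blocks form a direct summand. The image under $M_0$ of a basis of this summand is linearly independent at $\mu$, so the determinant of the basis has order $-\kappa_\calI$.

Choose a basis adapted to the initial segments of our order. It forms a matrix $\Xi$, block-triangular for this order, such that $M_0\Xi$ is holomorphic and invertible at $\mu$. Its $\beta$th diagonal block has a determinant of order $\kappa_{\calI_\beta}-\kappa_{\calI_\beta\cup\{\beta\}}$.

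By \eqref{e:main}, the matrices
\[
M_k\,\rme^{-\rmi\Theta_k}\Xi\,\rme^{\rmi\Theta_k}=T_kM_0\Xi\,\rme^{\rmi\Theta_k}
\]
are holomorphic in a fixed disc around $\mu$ and have determinant $\det\Xi$. On a small circle around $\mu$ we have $\rme^{-\rmi\Theta_k}\Xi\,\rme^{\rmi\Theta_k}\to\Xi_\rmd$, by the choice of the order. Hence $M_\infty\Xi_\rmd$ is holomorphic and invertible at $\mu$, and the assertion follows.
\end{proof}

Fix $\mu$ and $\alpha$. Take a closed disc $U\subset\bbC_+$ centred at $\mu$ and containing no zero of $\Delta$ other than possibly $\mu$. Let $\varphi(z,\lambda)$ be the $e_{[d_\alpha]}$ component of $J^-_{d_\alpha}$. Uniformly on $U$, $\varphi\to1$ as $x\to-\infty$ and $\varphi\to\Delta_\alpha$ as $x\to+\infty$.

In the situation of \eqref{e:delta} we have $\varphi(z_k+z)\to\delta^-\wt\varphi(z)$, where $\delta^-=\delta^-_{d_\alpha}$. By \eqref{e:div}, neither $\delta^-$ nor $\wt\Delta_\alpha$ vanishes on $U\setminus\{\mu\}$. If $\wt\gamma$ takes values in $H$ for $|t|\le1$, then by \eqref{e:gauge} it is constant there, and $\wt\varphi(0)=1$.

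We claim that for sufficiently large $L$ and $R$, and then for all large $k$, the function $\varphi(t_k,x,\cdot)$ has no zeros on $\partial U$ as long as $x$ lies outside the windows
\[
|x-x_k^{(l)}|<R,\qquad l\le L .
\]
Otherwise (ii) provides a sequence of points at which such zeros occur, and along which the translates converge to a limit lying in $H$ for $|t|\le1$. A subsequence of the functions $\varphi$ then tends to $\delta^-$, which has no zeros on $\partial U$. This is a contradiction.

So the number of zeros of $\varphi(t_k,x,\cdot)$ in $U$ is constant on each interval between the windows. It equals $0$ on the leftmost interval and $\ord_\mu\Delta_\alpha$ on the rightmost one. At the two ends of the $l$th window, $\varphi$ tends to $\delta^-\varphi^{(l)}(0,\mp R)$. For large $R$ these functions are close to $\delta^-$ and to $\delta^-\Delta_\alpha^{(l)}$ respectively. By Hurwitz's theorem the number of zeros increases across the window by $\ord_\mu\Delta_\alpha^{(l)}$. This holds for all large $L$, which proves \eqref{e:total}.

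Now let $v$ be noncritical and different from all the $v_l$. By (ii), every limit of the translates by $(t_k,vt_k)$ lies in $H$ for $|t|\le1$. By \eqref{e:Mprop} and Lemma \ref{l:4}, the corresponding $\delta^-$ has order $\nu_\alpha(\mu,v)$ at $\mu$. So this is the number of zeros at $x=vt_k$ for large $k$. For two such velocities $v<v'$ we obtain
\[
\sum_{l:\,v<v_l<v'}\ord_\mu\Delta_\alpha^{(l)}=\nu_\alpha(\mu,v')-\nu_\alpha(\mu,v).
\]
Only finitely many terms are nonzero, so shrinking the interval gives \eqref{e:rule}.

Each $\gamma^{(l)}$ is nonconstant. By Proposition \ref{p:2} it has at least one eigenvalue, and its poles are among its eigenvalues. By \eqref{e:total} and \eqref{e:rule}, each of these is an eigenvalue of $\gamma$ for which $v_l$ is critical. In particular $|v_l|<1$.

If $\Delta$ has finitely many zeros, then \eqref{e:total} bounds the number of solitons, and each product \eqref{e:sol} is finite by Proposition \ref{p:2}. Finally, \eqref{e:total} shows that the family is empty exactly when $\gamma$ has no eigenvalues, whatever the sequence $t_k$. Together with (i) and (ii), this gives the last assertion and completes the proof of the theorem. \qed

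\subsection{Decay and fusion}

The same proof applies to $t_k\to-\infty$. The order of the blocks is then reversed, and the right side of \eqref{e:rule} changes sign. Thus one collection of integers $\kappa_\calI$ determines both the incoming and the outgoing multiplicities at every velocity, in the presence of arbitrary radiation. The totals \eqref{e:total} agree, but the solitons carrying them may differ.

For example, take $n=s=3$ and a single factor in \eqref{e:sol}, with $u_1=(1,1,1)$. The field is away from $H$ only near the lines where the two largest of the numbers $\im\theta_\alpha(z;\mu_1)$ coincide. If the points $(a_\alpha,b_\alpha)$ are not collinear, these lines form three rays. One soliton of velocity $v_{13}$ is seen in one direction of time, and two solitons of velocities $v_{12}$ and $v_{23}$ in the other. This is the classical form of the decay studied in \cite{MirFer}, and it parallels the three-wave interaction \cite{Kau}. The formula \eqref{e:rule} extends this picture to all solutions of finite energy.

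\section{Conclusion}

We have proved soliton resolution for the unitary non-abelian loop Toda equations, with no assumption on the solution other than finite energy. The dressing method turns out to be complete: it produces everything that remains visible at large times. The velocities and multiplicities of the emerging solitons are given by \eqref{e:vel} and \eqref{e:rule}.

The radiation is controlled here in the uniform norm only, and no rate of decay is obtained. We have not shown that the phases and internal orientations of the solitons are independent of the subsequence. It would be interesting to describe them for decaying data. Other compact groups are covered when they have a faithful representation that orders the eigenvalues of $c_+$ and $c_-$ in the same way. The remaining cases, such as $\mathrm E_8$ with generic masses, would require Jost solutions built from highest weight representations in place of exterior powers.

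\end{document}
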